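\documentclass{amsart}

\usepackage[left=1.25in, right=1.25in, top=1.5in, bottom=1.5in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\bF}{\mathbf F}
\newcommand{\Jet}{\operatorname{Jet}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
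\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Higher cohomology of separably rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The structure sheaf of a smooth projective rationally connected complex variety
has no higher cohomology. For separably rationally connected varieties in
characteristic \(p\), this was known in degree one. We prove it in every degree,
in every dimension, and for every prime \(p\). We show that on any smooth variety
a Frobenius power of a nonzero class remains nonzero in the cohomology of the jet
scheme, taken equivariantly for infinitesimal translations. On a separably
rationally connected variety we kill this equivariant class by deforming unions
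of very free curves to cyclic covers of the line. It follows that
\(\chi(\cO_X)=1\), that Witt vector cohomology vanishes integrally in positive
degrees, and that line bundles are unobstructed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth projective variety \(X\) over an algebraically closed field is
\emph{separably rationally connected} if it carries a very free curve, that is, a
morphism \(f:\PP^1\to X\) with \(f^*T_X\) ample. Restriction to such curves shows
that \(H^0(X,\Omega^i_X)=0\) for \(i>0\) \cite[IV.3.8]{Kol96}. Over the complex
numbers, Hodge symmetry turns this into \(H^i(X,\cO_X)=0\).

In characteristic \(p\) there is no Hodge symmetry, and it has been an open
question whether the second vanishing holds. The case \(i=1\) follows from work of
Biswas--dos Santos \cite{BdS13} and was proved by Gounelas \cite{Gou14}, who points
out how little is known for \(i>1\). Some separability hypothesis is needed.
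Waldron--Witaszek \cite{WW26} recently found a smooth Fano fourfold, hence a
rationally chain connected one, with \(H^1(X,\cO_X)\ne0\). We answer the question
in all degrees.

\begin{thmletter}[Vanishing; Theorem~\ref{thm:main}]
Let \(X\) be a smooth projective separably rationally connected variety over an
algebraically closed field of characteristic \(p>0\). Then
\[
  H^i(X,\cO_X)=0\qquad\text{for all } i>0 .
\]
\end{thmletter}

The only vanishing theorem at our disposal is that of Serre, and it applies after
pulling back by a high power of Frobenius. The difficulty is that such a pullback
destroys the Frobenius-nilpotent part of \(H^i(X,\cO_X)\). The first part of the
paper (\S\ref{sec:jets}) shows how to retain this part. Let \(q=p^e\le q'\) be powers
of \(p\), and let \(\Jet_{q'}X\) be the scheme of morphisms
\(f:\Spec k[z]/(z^{q'})\to X\). The group scheme \(\alpha_q\) acts on it by
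translating \(z\). Evaluation at the origin is not invariant under this action, but
\[
  \psi:\Jet_{q'}X\longrightarrow X,\qquad f\longmapsto F_X^e(f(0)),
\]
is invariant.

\begin{thmletter}[Detection on jets; Theorem~\ref{thm:detection}]
Let \(X\) be any smooth variety. If \(q>i\), then
\[
  \psi^*:H^i(X,\cO_X)\longrightarrow
  H^i\bigl(\alpha_q,R\Gamma(\Jet_{q'}X,\cO)\bigr)
\]
is injective for every \(q'\ge q\).
\end{thmletter}

The second part (\S\S\ref{sec:covers} and~\ref{sec:vanishing}) uses rational curves
to prove the opposite statement. Theorem~A is the combination of the two.

\begin{thmletter}[Vanishing on jets; Theorem~\ref{thm:jet-vanishing}]
Let \(X\) be smooth, projective and separably rationally connected, and let
\(\xi\in H^i(X,\cO_X)\) with \(i>0\). Then there are arbitrarily large \(q\) such that
\(\psi^*\xi=0\) for \(q'\gg q\).
\end{thmletter}

Here is the idea of the proof. A very free curve from a base point \(x_0\) to \(x\)
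trivializes \(\xi\) at \(x\), and we must compare the trivializations given by
different curves. Any \(m\) curves that agree to high order at both ends glue to a
morphism from a split cyclic cover \(y^m=s^m\) of the line. We place this cover in a
complete family of cyclic covers, over a base of dimension greater than \(i\), in
which \(R^1\pi_*\cO\) has an anti-ample quotient. The morphism deforms along the
family, and the comparison class deforms with it. For large \(m\) the class extends
to a compactified space of maps, and Serre vanishing then kills its Frobenius
pullback. Higher coherences come from iterating the covers. To obtain equivariance
under \(\alpha_q\), we allow the end of the curve to split into several marked
points. The spaces involved are of finite type and independent of \(q\), which
enters only through the Frobenius neighbourhood of the locus where the points
coincide.

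Theorem~A holds over any field by flat base change. We draw the following
consequences in \S\ref{sec:applications}.

\begin{thmletter}[Applications; Corollaries~\ref{cor:witt}, \ref{cor:families} and~\ref{cor:index}]
Let \(X\) be a smooth projective separably rationally connected variety over an
algebraically closed field \(k\) of characteristic \(p\), and let \(j>0\).
\begin{enumerate}
\item The groups \(H^j(X,W\cO_X)\) and \(H^j_{\mathrm{\acute et}}(X,\mathbb Z/p^n)\) and
the Artin--Mazur functor \(\Phi^j_X\) vanish. Frobenius on
\(H^j_{\mathrm{crys}}(X/W)\) is divisible by \(p\).
\item Every line bundle on \(X\) extends, uniquely up to isomorphism, to every
projective deformation of \(X\) over a complete noetherian local ring.
\item Every model of \(X\) over a subfield of \(k\) has a zero-cycle of degree
\(\prod_\ell\ell^{\lfloor\dim X/(\ell-1)\rfloor}\), where \(\ell\) runs over the primes.
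\end{enumerate}
\end{thmletter}

\medskip
\noindent\textbf{Relation to prior work.}
Besides the degree-one theorem \cite{BdS13,Gou14,GJ18}, vanishing was known for
smooth Fano threefolds \cite{SB97,Kaw21}. Esnault \cite{Esn03} used the
decomposition of the diagonal to show that \(H^i(X,W\cO_X)[1/p]=0\) for \(i>0\) when
\(X\) is rationally chain connected. With the action of correspondences constructed
by Chatzistamatiou--R\"ulling \cite{CR11}, the same method gives Theorem~A if a
prime-to-\(p\) multiple of the diagonal decomposes. That condition can fail already
for conic bundles over the plane \cite{ABBB21}, and we make no use of it. The recent
work on the integral Hodge and Tate conjectures for one-cycles on rationally
connected varieties \cite{IHC26,TX26} also extracts integral information from very
free curves. Our argument does not depend on it.

Several ingredients adapt known ideas. Moving a curve in moduli while carrying along
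its map to \(X\) goes back to Graber--Harris--Starr \cite{GHS03}. The cyclic covers
with small weights are modelled on those of Deligne--Mostow \cite{DM86}. Killing
negatively twisted cohomology by Frobenius is familiar from \cite{HH92,Bha12}. The
chains of \S\ref{sec:polar} are a relative version of the polar chains of
Khesin--Rosly \cite{KR03}, and our cubes are a variant of the cubical construction of
Eilenberg--Mac\,Lane \cite{EM51}. Theorem~B is an infinitesimal relative of Steenrod's
identification of the Tate cohomology of a \(p\)-th tensor power with a Frobenius
twist (see \cite{Kal08}). Its proof tests freeness on a subalgebra
\(k[\partial]/(\partial^p)\), as in the theory of support varieties \cite{SFB97}.

\medskip
\noindent\textbf{Broader perspective.}
In terms of the de Rham--Witt complex \cite{Ill79,IR83}, Esnault's theorem says that
the first column of the slope spectral sequence is torsion in positive degrees. This
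leaves room for finite torsion and for dominoes, which are not finitely generated
over \(W\). Frobenius is nilpotent on the domino part of that column, so the dominoes
disappear on the perfection of \(X\). Theorem~A removes both kinds of torsion.
Theorem~B uses no rational curves, and it may be useful wherever a vanishing
statement is accessible only after Frobenius pullback.

\medskip
\noindent\textbf{Notation and conventions.}
The field \(k\) is algebraically closed of characteristic \(p>0\), and \(F\) is the
absolute Frobenius. We always have \(q=p^e\) with \(e\ge1\). Outside
\S\ref{sec:jets}, the variety \(X\) is smooth, projective and separably rationally
connected, with a fixed polarization and a fixed point \(x_0\in X(k)\). We also fix
\(\xi\in H^i(X,\cO_X)\) with \(i>0\). The main objects are the following.

\smallskip
\begin{tabular}{@{}p{0.26\textwidth}@{\hspace{1em}}p{0.64\textwidth}@{}}
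\(\cZ_0\), \(\cZ_1\), \(\cP\) & sheaves of polar cycles and chains (\S\ref{sec:polar})\\[2pt]
\(\kappa=(\tau,\sigma,I,J)\) & a cell (Definition~\ref{def:cells})\\[2pt]
\(C_\kappa\to W_\kappa\) & its family of covers of the line (Construction~\ref{cons:curves})\\[2pt]
\(M_\kappa\), \(\widehat M_\kappa\) & its spaces of maps and of pointed maps to \(X\) (Construction~\ref{cons:maps}, \S\ref{sec:transgression})\\[2pt]
\(M^+\), \(M^0\) & the active and the special part of the diagram \(M\)\\[2pt]
\(M_\kappa[q]\) & the Frobenius neighbourhood of the locus where all marked points coincide (\S\ref{sec:special})
\end{tabular}

\section{Recollections on rational curves and diagrams}\label{sec:recollections}

This section collects three tools. In \S\ref{sec:interpolation} we interpolate jets by
very free curves, which is the only use we make of rational connectedness. In
\S\ref{sec:diagrams} we prepare Serre vanishing for finite diagrams of schemes. In
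\S\ref{sec:polar} we integrate \(\xi\) along families of curves, in a way that
respects linear relations among them.

\subsection{Interpolation}\label{sec:interpolation}

Any two points of \(X\) lie on a very free curve \cite[Theorem~IV.3.9]{Kol96}. The
extension to jets is standard (compare \cite{HT06}). We include a proof that is valid
in every characteristic.

\begin{lemma}\label{lem:interpolation}
Let \(D\subset\PP^1\) be a finite subscheme and let \(a\ge0\). Every morphism
\(u:D\to X\) extends to a morphism \(f:\PP^1\to X\) with \(H^1(\PP^1,f^*T_X(-a))=0\).
\end{lemma}

\begin{proof}
Choose \(f_0:\PP^1\to X\) with \(H^1(f_0^*T_X(-D-a))=0\), for instance a multiple cover
of a very free curve. There is a morphism \(h:D\times\PP^1\to X\) that is very free on
each reduced component and restricts to \(u\) on \(D\times0\) and to \(f_0|_D\) on
\(D\times\infty\). Indeed, it exists on \(D_{\mathrm{red}}\times\PP^1\), and the
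obstructions to thickening it lie in groups \(H^1(\PP^1,h^*T_X(-2))=0\).

Blow up \(\PP^1\times\mathbb A^1\) along \(D\times0\). The result is flat over
\(\mathbb A^1\), and \(f_0\) and \(h\) glue to a morphism \(f'\) on its special fibre
\(\PP^1\cup(D\times\PP^1)\). The strict transform \(\widetilde D\) of
\(D\times\mathbb A^1\) meets this fibre in \(D\times0\). The ideal of \(D\times\PP^1\) in
the fibre is \(\cO_{\PP^1}(-D)\), so \(H^1\) vanishes for \(f'^*T_X(-\widetilde D)\) and
for \(f'^*T_X\otimes\cO_{\PP^1}(-a)\). By the first vanishing, \(f'\) deforms to a
general fibre while remaining equal to \(u\) on \(\widetilde D\). The second gives the
required condition by semicontinuity.
\end{proof}

\subsection{Cohomology of diagrams}\label{sec:diagrams}

Let \(\bF\subset k\) be a finite field. A \emph{cell category} is a finite category
\(\cC\) with two further data. The first is a degree \(|\kappa|\ge0\) for each object,
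which every nonidentity arrow lowers. The second is a differential on the sum
\(\bigoplus_\kappa\bF[\kappa]\) of linearized representable presheaves, where
\(\bF[\kappa]\) has homological degree \(|\kappa|\). Thus the differential is a formal
linear combination of arrows.

A \emph{diagram} is a functor \(\kappa\mapsto S_\kappa\) from \(\cC\) to schemes. A
module \(\mathcal F\) on it consists of \(\cO\)-modules \(\mathcal F_\kappa\) and
transitive maps \(\phi^*\mathcal F_{\kappa'}\to\mathcal F_\kappa\) for the arrows
\(\phi:\kappa\to\kappa'\). Derived direct images and tensor products are computed cell
by cell. Using an injective resolution, the differential of \(\cC\) assembles the
complexes \(R\Gamma(S_\kappa,\mathcal F_\kappa)[-|\kappa|]\) into a total complex. We
write \(H^j(S,\mathcal F)\) for its cohomology. If
\(H^j(S_\kappa,\mathcal F_\kappa)=0\) for all \(\kappa\) and all \(j<a\), then
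\(H^j(S,\mathcal F)=0\) for \(j<a\).

Suppose that \(S\) is a diagram of schemes of finite type over a variety \(P\), and that
\(\cL\) is a line bundle on \(P\). The sheaves \(\bF[S_\kappa]\) on the big \'etale site of
\(P\) form a complex \(\bF[S]\), and
\(H^j(S,\cL)=\operatorname{Ext}^j(\bF[S],\cL)\).

\begin{lemma}[Flat factorization]\label{lem:factorization}
Let \(W\) be a diagram of smooth quasi-projective varieties, and let \(E\to K\) be a
morphism in the derived category of modules on \(W\). Assume that each \(E_\kappa\) is
perfect, and that each \(K_\kappa\) is represented by a bounded complex of flat
quasi-coherent sheaves in degrees \(\ge0\). Then \(E\to K\) factors through an object
\(E'\) such that each \(E'_\kappa\) is represented by a bounded complex of vector
bundles in degrees \(\ge0\).
\end{lemma}

\begin{proof}
Consider first one cell \(\kappa\). The morphism is a class in
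\(H^0(W_\kappa,E_\kappa^\vee\otimes^{\mathbf L}K_\kappa)\). By flatness,
\((\tau^{>0}E_\kappa^\vee)\otimes^{\mathbf L}K_\kappa\) lies in degrees \(>0\), so the
class lifts to \((\tau^{\le0}E_\kappa^\vee)\otimes^{\mathbf L}K_\kappa\). Hence
\(E_\kappa\to K_\kappa\) factors through \(T:=(\tau^{\le0}E_\kappa^\vee)^\vee\). This
complex has the required form because \(W_\kappa\) is smooth and quasi-projective.

Let \(U\) be the fibre of \(E_\kappa\to T\). Evaluation at \(\kappa\) has a derived left
adjoint \(\kappa_!\), given by
\((\kappa_!U)_{\kappa'}=\bigoplus_{\phi:\kappa'\to\kappa}L\phi^*U\). The composite
\(\kappa_!U\to E\to K\) is zero by adjunction, so we may replace \(E\) by the cone of
the first map. The new object has perfect components, its component at \(\kappa\) is
\(T\), and the other components of degree \(\le|\kappa|\) are unchanged. Now treat the
cells in order of increasing degree.
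\end{proof}

\begin{lemma}[Serre vanishing off a point]\label{lem:serre}
Let \(Y\) be smooth and projective of dimension \(a\), let \(o\in Y(k)\), and let \(\cL\)
be anti-ample. For a vector bundle \(\mathcal V\) on \(Y\setminus o\), one has
\(H^j(Y\setminus o,\mathcal V\otimes\cL^q)=0\) for \(j<a-1\) and \(q\gg0\).
\end{lemma}

\begin{proof}
Extend \(\mathcal V\) to a coherent sheaf on \(Y\). For \(j<a\), the sheaf
\(\mathcal Ext^{a-j}(\mathcal V\otimes\cL^q,\omega_Y)\) is supported at \(o\). Its stalk
is dual to \(H^j_o(Y,\mathcal V\otimes\cL^q)\) by local duality. For \(q\gg0\) it is also
dual to \(H^j(Y,\mathcal V\otimes\cL^q)\), by Serre duality and Serre vanishing. Thus
\(H^j_o\to H^j\) is bijective for \(j<a\), and the localization sequence gives the claim.
\end{proof}

\subsection{Polar chains}\label{sec:polar}

We work on the big \'etale site of schemes of finite type over a variety \(P\). Fix a
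line bundle \(\cL\) on \(P\) and an injective resolution \(\cL\to\mathcal I\) by
\(\cO\)-modules on this site. Fix also a finite affine cover of \(X\) and a \v Cech
cocycle representing \(\xi\).

For a closed subscheme \(\Gamma\subset X\times S\), let \(K_\Gamma\) be the complex of
sheaves that sends \(S'\to S\) to the alternating \v Cech complex of
\(\cO_{\Gamma\times_SS'}\). For \(a=0,1\), let \(\cE_a\) be the sheafification of
\[
  S\longmapsto\varinjlim_\Gamma\Hom^\bullet(K_\Gamma,\mathcal I|_S),
\]
where \(\Gamma\) runs over the subschemes with fibres of dimension \(\le a\) over \(S\).
For such \(\Gamma\), the cohomology of \(K_\Gamma\) lies in degrees \(\le a\). Hence that
of \(\cE_a\) lies in degrees \(\ge-a\). The quotient \(\cE_1/\cE_0\) is obtained in the
same way from the complexes \(\ker(K_\Gamma\to K_\Delta)\), with \(\Delta\subset\Gamma\)
finite over \(S\), and its cohomology lies in degrees \(\ge-1\). Put
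\[
  \cZ_0:=\mathcal H^0(\cE_0),\qquad
  \cZ_1:=\mathcal H^{-1}(\cE_1),\qquad
  \cP:=\mathcal H^{-1}(\cE_1/\cE_0).
\]
There is an exact sequence \(0\to\cZ_1\to\cP\to\cZ_0\). We write \(\cZ_0'\) for the
image of the last map, which we call the \emph{boundary}. Evaluation on the chosen
cocycle is a chain map \(\cE_1\to\mathcal I[i]\). It gives morphisms
\[
  \xi_0:\cZ_0\longrightarrow\cL[i],\qquad \xi_1:\cZ_1\longrightarrow\cL[i-1]
\]
in the derived category.

\begin{lemma}[Stokes formula]\label{lem:stokes}
Up to sign, \(\xi_0|_{\cZ_0'}\) is the composite of the connecting morphism
\(\cZ_0'\to\cZ_1[1]\) with \(\xi_1[1]\).
\end{lemma}

\begin{proof}
A morphism from a sheaf to a complex in degrees \(\ge0\) is determined by its effect on
\(\mathcal H^0\). Hence the canonical maps \(\cP[1]\to\cE_1/\cE_0\) and
\(\cZ_0'\to\cE_0\) extend to a morphism of triangles from
\(\cZ_0'\to\cZ_1[1]\to\cP[1]\) to \(\cE_0\to\cE_1\to\cE_1/\cE_0\). The middle map is the
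identity on \(\mathcal H^{-1}\) because \(\cZ_1\to\cP\) is injective, so it is the
canonical map. Now compose with \(\cE_1\to\mathcal I[i]\).
\end{proof}

\begin{construction}[Chains from curves]\label{cons:chains}
Let \(\pi:C\to S\) be a flat projective family of curves, and let \(\Delta\subset C\) be
a closed subscheme that is finite and flat over \(S\), with ideal \(I_\Delta\). Let
\(f:C\to X\) be a morphism and \(\theta:R^1\pi_*I_\Delta\to\cL\) a linear map. If
\(\Gamma\) and \(\Delta'\) are the images of \(C\) and \(\Delta\) in \(X\times S\), then
\(\theta\) induces a map \(\mathcal H^1(\ker(K_\Gamma\to K_{\Delta'}))\to\cL\). This is a
section
\[
  [C,\Delta,f,\theta]\in\cP(S).
\]
It is linear in \(\theta\) and commutes with base change. It lies in \(\cZ_1(S)\) when
\(\Delta\) is empty. For a morphism of pairs \(\iota:(C_1,\Delta_1)\to(C,\Delta)\) over
\(S\), the definition gives
\begin{equation}\label{eq:pushforward}
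  [C,\Delta,f,\theta_1\circ\iota^*]=[C_1,\Delta_1,f\circ\iota,\theta_1].
\end{equation}
If \(\cL\) is trivialized on \(S\), the graph of a morphism \(x:S\to X\) similarly gives
\([x]\in\cZ_0(S)\), and \(\xi_0[x]=x^*\xi\). For \(c\in\mathbb A^1(S)\) and
\(f:\PP^1_S\to X\), the form \(dz/(z-c)\) defines a chain with \(\Delta=c+\infty\) by
Serre duality. Its boundary is \(\pm([f(c)]-[f(\infty)])\).
\end{construction}

\section{Jets and infinitesimal translations}\label{sec:jets}

In this section \(X\) is any smooth variety, and we prove Theorem~B. We first treat the
affine line, where the statement reduces to the absence of fixed points. The general
case follows by resolving the sheaf of \(q\)-th powers by jet differentials.

Put \(G=\alpha_q\). A \(G\)-module is a module over
\(kG=k[\partial_0,\dots,\partial_{e-1}]/(\partial_0^p,\dots,\partial_{e-1}^p)\), where
\(\partial_a\) is the Hasse derivative of order \(p^a\). Put \(\partial=\partial_{e-1}\). We
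call a module \emph{\(\partial\)-free} if it is free over \(k[\partial]/(\partial^p)\).
Equivalently, the doubly infinite complex with differentials alternately \(\partial\)
and \(\partial^{p-1}\) is exact. If two terms of a short exact sequence are
\(\partial\)-free, then so is the third.

Let \(G\) act by translation on the polynomials \(v_0+v_1z+\dots+v_{q-1}z^{q-1}\), and
hence on the graded ring \(k[v_0,\dots,v_{q-1}]\). Each \(v_a^q\) is invariant. Put
\(B=k[v_0,\dots,v_{q-1}]/(v_0^q)\).

\begin{lemma}\label{lem:free}
For \(n>0\) and every finite-dimensional \(G\)-module \(L\), the module \(B_n\otimes L\) is
\(\partial\)-free.
\end{lemma}

\begin{proof}
The module \(B\otimes L\) is finite free over \(A=k[v_1^q,\dots,v_{q-1}^q]\), and \(G\)
acts \(A\)-linearly. Consider its fibre at a closed point of \(\Spec A\) other than the
origin. The fibre is supported at a nonzero polynomial \(f\) of degree \(<q\) with
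\(f(0)=0\). Such a polynomial is not \(G\)-invariant, so its stabilizer is
\(H=\alpha_{p^a}\) with \(a<e\). The powers of the ideal of the orbit \(G/H\) filter the
fibre by equivariant sheaves on \(G/H\). Their spaces of sections have the form
\(\Hom_{kH}(kG,-)\), and these are \(\partial\)-free because
\(kG=kH\otimes k[\partial_a,\dots,\partial_{e-1}]/(\partial_a^p,\dots,\partial_{e-1}^p)\).

By the fibrewise criterion, \(B\otimes L\) is therefore flat over
\(A[\partial]/(\partial^p)\) away from the origin. So every term of its \v Cech complex
for \(v_1^q,\dots,v_{q-1}^q\) is \(\partial\)-free. The only local cohomology of \(B\) at
the origin is the top one. It is spanned by the monomials
\(v_0^{a_0}\cdots v_{q-1}^{a_{q-1}}\) with \(0\le a_0<q\) and \(a_1,\dots,a_{q-1}<0\),
which have degree \(\le0\). In degree \(n>0\) the \v Cech complex is thus a finite
resolution of \(B_n\otimes L\) by \(\partial\)-free modules.
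\end{proof}

\begin{theorem}[Detection on jets]\label{thm:detection}
For powers \(q\le q'\) of \(p\) with \(q>i\), the map
\(\psi^*:H^i(X,\cO_X)\to H^i(G,R\Gamma(\Jet_{q'}X,\cO))\) is injective.
\end{theorem}

\begin{proof}
The scheme \(\Jet_{q'}X\) is affine over \(X\). Let \(\cR=\bigoplus_{w\ge0}\cR_w\) be its
sheaf of functions, graded so that the coefficient of \(z^w\) has weight \(w\). Then
\(\cR_0=\cO_X\), the operator \(\partial\) raises the weight by \(q/p\), and \(\psi^*\) is
induced by \(\cO_X\xrightarrow{\sim}\cO_X^q\subset\cR^G\).

\emph{Step 1: the local structure of \(\cR\).}
Choose \'etale coordinates \(x_\nu\) on an affine open of \(X\). Let \(R\) be the
polynomial ring on the coefficients \(x_{\nu,w}\) of \(z^w\), for \(0\le w<q'\). Since
\(\cO_X=\cO_X^q\otimes_{k[x^q]}k[x]\), we have
\[
  \cR=\cO_X^q\otimes_{k[x^q]}R,
\]
where the first factor is flat and has trivial \(G\)-action. The decomposition
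\(k[z]/(z^{q'})=\bigoplus_lz^{ql}k[z]_{<q}\) is \(G\)-stable. It exhibits \(R\) as a tensor
product of copies of \(k[v_0,\dots,v_{q-1}]\), with the \(x_{\nu,ql}\) in the role of
\(v_0\).

Let \(R'\subset R\) be the subring generated by the \(x_{\nu,ql}^q\). Filter each factor
by the powers of \(v_0^q\). In each polynomial degree, \(R/R'\) then acquires a finite
filtration by modules \(B_{n_1}\otimes B_{n_2}\otimes\cdots\) with some \(n_a>0\). It is
\(\partial\)-free by Lemma~\ref{lem:free}. Hence so is \(\cR/\cR'\), where
\(\cR'=\cO_X^q\otimes_{k[x^q]}R'\). The weights of \(\cR'\) are multiples of \(q^2\), and
\(\cR'_0=\cO_X^q\).

\emph{Step 2: a resolution of \(\cO_X^q\).}
Restriction from \(kG\) to \(k[\partial]/(\partial^p)\) maps \(R\Gamma(G,\cR)\) to the
complex \(\cR\xrightarrow{\partial}\cR\xrightarrow{\partial^{p-1}}\cR\to\cdots\). By the
grading, this has the direct summand
\[
  \mathcal S=\bigl[\cR_0\xrightarrow{\ \partial\ }\cR_{q/p}
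  \xrightarrow{\ \partial^{p-1}\ }\cR_q\xrightarrow{\ \partial\ }\cR_{q+q/p}
  \xrightarrow{\ \partial^{p-1}\ }\cR_{2q}\longrightarrow\cdots\bigr].
\]
As there are no negative weights, \(\mathcal S\) is also a direct summand of the doubly
infinite complex. By Step~1, its cohomology is therefore locally that of the
subcomplex given by \(\cR'\). The terms of \(\mathcal S\) in degrees \(0<j<2q\) have weight
strictly between \(0\) and \(q^2\). Thus \(\mathcal H^0(\mathcal S)=\cO_X^q\), and
\(\mathcal H^j(\mathcal S)=0\) for \(0<j<2q\). It follows that
\(H^i(X,\cO_X^q)\to H^i(X,\mathcal S)\) is bijective. This map factors through
\(H^i(G,R\Gamma(\Jet_{q'}X,\cO))\), which proves the theorem.
\end{proof}

\section{The diagram of cyclic covers}\label{sec:covers}

We return to the separably rationally connected variety \(X\) and the class \(\xi\). In
\S\ref{sec:construction} we construct a diagram \(M\) of spaces of maps. It has a
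special part \(M^0\), made of tuples of rational curves, and an active part \(M^+\), in
which their union is deformed. In \S\ref{sec:special} we show that \(M^0\) sees the
class \(\psi^*\xi\). In \S\ref{sec:transgression} we show that on \(M^0\) the class \(\xi\)
is the coboundary of a class on \(M^+\).

\subsection{Cells, curves and maps}\label{sec:construction}

Put \(N=i+1\) and \([N]=\{1,\dots,N\}\). A \emph{direction} is a pair \(d=(\rho,l)\) with
\(\emptyset\ne\rho\subseteq[N]\) and \(l\in[N]\). Let \(\cD\) be the set of directions.
Fix an integer \(m\) prime to \(p\), and define \(n\), so that
\begin{equation}\label{eq:constants}
  m\ge2N^2|\cD|,\qquad n=mN^2|\cD| .
\end{equation}
Let \(\mu\subset k^\times\) be the group of \(m\)-th roots of unity, and let
\(\bF=\mathbb F_p(\mu)\). Put \(\chi(\zeta)=\zeta^{-1}/m\) for \(\zeta\in\mu\), so that
\(\sum_\zeta\chi(\zeta)=0\).

\begin{definition}[Cells]\label{def:cells}
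A \emph{cell} is a tuple \(\kappa=(\tau,\sigma,I,J)\), where \(\sigma\) is a chain of
nonempty subsets of \([N]\) and
\[
  \emptyset\ne\tau\subseteq\sigma,\qquad I\subseteq J\subseteq\tau\times[N].
\]
Its degree is \(|\sigma\setminus\tau|+|J\setminus I|\). We write \(\sigma_-\) and
\(\sigma_+\) for the smallest and the largest member of \(\sigma\). The category \(\cC\)
of cells is generated by the following arrows.
\begin{enumerate}
\item For \(\rho\in\sigma\setminus\tau\), the arrow \(a_\rho\) adds \(\rho\) to \(\tau\), and
\(b_\rho\) deletes \(\rho\) from \(\sigma\).
\item For \(d\in J\setminus I\), the arrow \(a_d\) adds \(d\) to \(I\). For each
\(\zeta\in\mu\), an arrow \(b_{d,\zeta}\) deletes \(d\) from \(J\).
\end{enumerate}
The relations say that arrows belonging to different elements of
\((\sigma\setminus\tau)\sqcup(J\setminus I)\) commute. The differential is
\[
  \sum_{\rho\in\sigma\setminus\tau}\pm(b_\rho-a_\rho)
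  +\sum_{d\in J\setminus I}\pm\Bigl(\sum_\zeta\chi(\zeta)b_{d,\zeta}-a_d\Bigr),
\]
with signs alternating along a fixed total order of all subsets and directions. The
cell is \emph{active} if \(I\ne\emptyset\) and \emph{special} if \(I=\emptyset\). The
active cells span a subcomplex and the special cells span the quotient, in which the
terms \(a_d\) are omitted. This gives cell categories \(\cC^+\) and \(\cC^0\).
\end{definition}

\begin{construction}[The covers]\label{cons:curves}
Let \(\Lambda_\sigma=\mathbb A^{\sigma_+}/\mathbb G_a\) be the affine space of
configurations \((c_j)_{j\in\sigma_+}\) on the \(z\)-line, up to translation. It carries
a universal projective line \(\PP_\sigma\) with sections \(c_j\) and \(\infty\). Setting
one \(c_j\) equal to \(0\) trivializes \(\PP_\sigma\). Every formula below is invariant
under translation. For \(\rho\subseteq\sigma_+\), put \(g_\rho=\prod_{j\in\rho}(z-c_j)\).

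Let \(P=\prod_{d\in\cD}\PP^N\), with coordinates \(t_d=(t_{d,0}:\dots:t_{d,N})\), and let
\(\cL=\cO(-1,\dots,-1)\). Let \(P_I\subset P\) be the locus where \(t_d=(1:0:\dots:0)\) for
all \(d\notin I\). On \(P_I\) we trivialize the factors of \(\cL\) with \(d\notin I\) by
\(t_{d,0}\). Write \(P_\emptyset=\{o\}\) and \(W_\kappa=\Lambda_\sigma\times P_I\). For
\(d=(\rho,l)\in J\), put
\[
  s_d=g_\rho^N,\qquad
  \Phi_d=t_{d,0}^m+\sum_{a=1}^Nt_{d,a}^m\bigl(g_\rho^{am}+g_\rho^{-am}\bigr).
\]
We regard \(s_d\) as a section of \(\cO(2N|\rho|\infty)\), so it vanishes at \(\infty\) to
order \(N|\rho|\). Define \(C_\kappa\to\PP_\sigma\times P_I\) by the equations
\[
  y_d^m=s_d^m\Phi_d\qquad(d\in J),
\]
where \(y_d\) is a section of \(\cO(2N|\rho|\infty)\) twisted by \(\cO(1)\) from the
\(d\)-th factor of \(P\). This is a finite flat cover, so \(C_\kappa\to W_\kappa\) is a flat
projective family of curves. For \(d\in J\setminus I\) the equation is \(y_d^m=s_d^m\).
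In that case \(y_d=\zeta s_d\) defines a closed immersion \(\iota_{d,\zeta}\) of the curve
for \(J\setminus\{d\}\) into \(C_\kappa\).
\end{construction}

\begin{construction}[The spaces of maps]\label{cons:maps}
Let \(B_\sigma\) be the \(\Lambda_\sigma\)-scheme of morphisms from the divisor
\(\{g_{\sigma_+}^n=0\}\) to \(X\). It is smooth of finite type. Let \(A_\sigma\) be the
\(\Lambda_\sigma\)-scheme of morphisms \(f\) from the fibres of \(\PP_\sigma\) to \(X\) that
have degree \(\le b\), are constant with value \(x_0\) on the divisor \(n\infty\), and
satisfy \(H^1(f^*T_X(-n(N+1)))=0\). The restriction map \(A_\sigma\to B_\sigma\) is
smooth. Its open images exhaust \(B_\sigma\) as \(b\) grows, by
Lemma~\ref{lem:interpolation}. We fix \(b\) so that it is surjective for all \(\sigma\).

For a special cell, let \(M_\kappa\) be the fibre product over \(B_\sigma\) of copies of
\(A_\sigma\) indexed by \(\mu^J\). For an active cell, let \(M_\kappa\) be the
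\(W_\kappa\)-scheme of morphisms \(f\) from the fibres of \(C_\kappa\) to \(X\) that have
degree \(\le bm^{|\cD|}\) and satisfy \(H^1(f^*T_X)=0\). In both cases \(M_\kappa\) is
quasi-projective and \emph{smooth over \(W_\kappa\)}.

For a special cell, a tuple \((f_\gamma)_{\gamma\in\mu^J}\) also defines a morphism
\(f:C_\kappa\to X\). To see this, embed \(\cO_{C_\kappa}\) in
\(\prod_\gamma\cO_{\PP_\sigma}\) by \(y_d\mapsto\gamma_ds_d\). The idempotents of the product
have denominator \(\prod_ds_d^{m-1}\). By \eqref{eq:constants}, the image therefore
contains the ideal \(\prod_\gamma\cO(-D)\), where \(D=n(\sum_jc_j+\infty)\). Since the
\(f_\gamma\) agree on \(D\), they glue. On each fibre this ideal has finite colength and
\(H^1(f_\gamma^*T_X(-D))=0\), so \(H^1(f^*T_X)=0\).

We now define the diagram \(M\). The arrow \(a_\rho\) acts as the identity, and \(b_\rho\)
forgets the marked points that are no longer present. The arrow \(a_d\) sends a morphism
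\(f:C_\kappa\to X\) to itself, over the inclusion \(P_I\subset P_{I\cup\{d\}}\). Finally,
\(b_{d,\zeta}\) sends \(f\) to \(f\circ\iota_{d,\zeta}\). On a special cell this selects the
\(f_\gamma\) with \(\gamma_d=\zeta\). The bound on the degree and the vanishing of \(H^1\)
pass to closed subcurves, so these maps are well defined. They satisfy the relations
of \(\cC\). Let \(M^+\) and \(M^0\) be the restrictions of \(M\) to \(\cC^+\) and \(\cC^0\).
\end{construction}

None of these choices depends on \(q\).

\subsection{The special cells}\label{sec:special}

Let \(\Lambda_\sigma[q]\subset\Lambda_\sigma\) be the finite subscheme defined by the
equations \((c_j-c_{j'})^q=0\). We use \([q]\) for base change to it. On \(B_\sigma[q]\), the
morphism \(\psi:f\mapsto F_X^e(f(c_j))\) is independent of \(j\).

The schemes \(B_\sigma\) form a diagram \(B\) indexed by the cells with \(J=\emptyset\),
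that is, by the pairs \((\tau,\sigma)\). There is a chain map \(\bF[M^0]\to\bF[B]\), given
by \(A_\sigma\to B_\sigma\) when \(J=\emptyset\) and by zero otherwise. Here we use
\(\sum\chi(\zeta)=0\). Pulling back \(\xi\) to the cells of degree zero thus defines classes
\(\psi^*\xi\) in \(H^i(B[q],\cO)\) and in \(H^i(M^0[q],\cO)\).

\begin{lemma}[Cubes]\label{lem:cubes}
For a nonempty set \(A\), consider the complex
\(T_r(A)=\bigoplus_{J\subseteq[r]}\bF[A^{\mu^J}]\), graded by \(|J|\), with differential
\(\sum_{d\in J}\pm\sum_\zeta\chi(\zeta)b_{d,\zeta}\). The kernel \(\widetilde T_r(A)\) of
\(T_r(A)\to T_r(\mathrm{pt})\) has homology only in degree \(r\).
\end{lemma}

\begin{proof}
We use induction on \(r\), for all \(A\) at once. The case \(r=0\) is trivial. The complex
\(\widetilde T_r(A)\) is the cone of
\[
  \delta=\sum_\zeta\chi(\zeta)\,\mathrm{pr}_{\zeta*}:
  \widetilde T_{r-1}(A^\mu)\longrightarrow\widetilde T_{r-1}(A).
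\]
Choose \(a_0\in A\). Let \(h:A\to A^\mu\) place \(a\) in the coordinate \(1\in\mu\) and \(a_0\)
in all the others. A constant map induces zero on \(\widetilde T_{r-1}\), so
\(\delta h_*=\chi(1)\,\mathrm{id}\). Hence \(\delta\) is split surjective, and its cone is
quasi-isomorphic to a direct summand of \(\widetilde T_{r-1}(A^\mu)[1]\).
\end{proof}

\begin{proposition}\label{prop:special}
If \(\psi^*\xi\) vanishes in \(H^i(M^0[q],\cO)\), then it vanishes in
\(H^i(\alpha_q,R\Gamma(\Jet_{q'}X,\cO))\) for \(q'\gg q\).
\end{proposition}

\begin{proof}
\emph{Step 1: from curves to their germs.}
Let \(B'\) be the diagram \(\kappa\mapsto B_\sigma\) on \(\cC^0\). The terms of its
differential that belong to directions are zero, so \(\bF[B[q]]\) is a direct summand of
\(\bF[B'[q]]\). Since \(A_\sigma\to B_\sigma\) is smooth and surjective, it is surjective on
strictly henselian local points. Hence \(\bF[M^0[q]]\to\bF[B'[q]]\) is surjective.

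Filter the kernel by \(|\sigma\setminus\tau|\). The stalks of the graded pieces are sums
of shifts of complexes \(\widetilde T_r(A)\), where \(r=N|\tau|>i\) and \(A\) is a fibre of
\(A_\sigma\to B_\sigma\) on points. By Lemma~\ref{lem:cubes}, the kernel has no homology in
degrees \(\le i\). So \(H^i(B[q],\cO)\to H^i(M^0[q],\cO)\) is injective, and \(\psi^*\xi\)
vanishes on \(B[q]\).

\emph{Step 2: from germs to equivariant jets.}
Put \(G=\alpha_q\). If all \(c_j^q\) are zero, then \(g_{\sigma_+}^n\) divides \(z^{q'}\) for
\(q'\gg q\). Restriction of jets therefore gives a morphism of diagrams
\[
  Y_\sigma:=(G^{\sigma_+}\times\Jet_{q'}X)/G\longrightarrow B_\sigma[q],
\]
which is compatible with the maps \(\psi\). Thus \(\psi^*\xi\) vanishes in \(H^i(Y,\cO)\).

Let \(K\) be the \v Cech complex of \(\Jet_{q'}X\) for a finite affine cover of \(X\). Then
\(H^*(Y,\cO)\) is the cohomology of \((E\otimes K)^G\), where
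\(E=\bigoplus_{(\tau,\sigma)}\cO(G)^{\otimes\sigma_+}\). The terms of \(E\) are free
\(kG\)-modules, so this is \(H^*(G,E\otimes K)\).

The chains \(\sigma\) are the simplices of the barycentric subdivision of the simplex
with vertex set \([N]\). The pairs \((\tau,\sigma)\) are the cells of the standard cubical
subdivision of that complex, and the open cell \((\tau,\sigma)\) lies in the interior of
the face \(\sigma_+\). By invariance under subdivision, \(E\) is quasi-isomorphic to the
simplicial cochain complex \(\bigoplus_{\rho\ne\emptyset}\cO(G)^{\otimes\rho}\). After
augmentation by \(k\), the latter is a shift of the \(N\)-th tensor power of
\([k\hookrightarrow\cO(G)]\). So the cone of \(k\to E\) has cohomology only in degree
\(N-1=i\). Hence \(H^i(G,K)\to H^i(G,E\otimes K)\) is injective.
\end{proof}

\subsection{Transgression to the active cells}\label{sec:transgression}

Let \(\cQ_\sigma\) be the algebra of functions on the divisor \(\{g_{\sigma_-}=0\}\), a
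finite free module on \(\Lambda_\sigma\). For a diagram \(S\) over the \(\Lambda_\sigma\), put
\[
  \widehat S_\kappa=S_\kappa\times_{\Lambda_\sigma}\Spec\cQ_\sigma ,
\]
and let \(c\) be the tautological root of \(g_{\sigma_-}\) on it. Arrows can only enlarge
\(\sigma_-\), so \(\widehat S\) is again a diagram. The maps \((f,c)\mapsto f(c)\) on the
cells of degree zero define a chain map \(\ev:\bF[\widehat M^0]\to\bF[X]\), where \(X\) lies
over \(o\in P\). We obtain a class \(\ev^*\xi\in H^i(\widehat M^0,\cL)\).

Write a local function on \(C_\kappa\) as \(\varphi=\sum_\epsilon\varphi_\epsilon y^\epsilon\),
with \(\epsilon\in\{0,\dots,m-1\}^J\), and consider the map
\begin{equation}\label{eq:theta}
  \varphi\longmapsto\varphi_{(1,\dots,1)}\prod_{d\in J}s_d\cdot\frac{dz}{z-c}.
\end{equation}
For \(d=(\rho,l)\in J\) we have \(\sigma_-\subseteq\rho\), so \(s_d\) vanishes along \(c\) and
\(\infty\). If \(J\ne\emptyset\), then \eqref{eq:theta} therefore takes values in regular
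relative forms on \(\PP_\sigma\), twisted by \(\cQ_\sigma\otimes\cL\). Applying \(R^1\pi_*\)
gives
\[
  \theta_\kappa:R^1\pi_*\cO_{C_\kappa}\longrightarrow\cQ_\sigma\otimes\cL .
\]
In this case put \(\Delta_\kappa=\emptyset\). If \(J=\emptyset\), put
\(\Delta_\kappa=c+\infty\); the same formula then defines \(\theta_\kappa\) on
\(R^1\pi_*I_{\Delta_\kappa}\). For \(d\in J\setminus I\), orthogonality of characters gives
\begin{equation}\label{eq:slices}
  \theta_\kappa=\sum_\zeta\chi(\zeta)\,\theta_{\kappa'}\circ\iota_{d,\zeta}^*,
\end{equation}
where \(\kappa'\) is the cell with \(d\) deleted. When \(J=\{d\}\), this is an identity on
\(R^1\pi_*\) of the ideal of the preimage of \(c+\infty\).

\begin{proposition}\label{prop:transgression}
The chains \([C_\kappa,\Delta_\kappa,f,\theta_\kappa]\) on the cells of degree zero define a
chain map \(\bF[\widehat M]\to\cP\) that sends \(\bF[\widehat M^+]\) to \(\cZ_1\). Let
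\(\beta\in H^{i-1}(\widehat M^+,\cL)\) be the composite of the latter map with \(\xi_1\).
Then the connecting homomorphism sends \(\beta\) to
\(\pm\ev^*\xi\in H^i(\widehat M^0,\cL)\).
\end{proposition}

\begin{proof}
There are two kinds of cells of degree one. If \(\sigma\setminus\tau=\{\rho\}\), the chains
pulled back along \(a_\rho\) and \(b_\rho\) are given by the same data. If
\(J\setminus I=\{d\}\), the required relation follows from \eqref{eq:slices} and
\eqref{eq:pushforward}. So we have a chain map, and \(\Delta_\kappa\) is empty for active
cells. By Construction~\ref{cons:chains}, the induced map
\(\bF[\widehat M^0]\to\cZ_0'\) is \(\ev\) followed by \(x\mapsto\pm([x]-[x_0])\). Its
composite with \(\xi_0\) is \(\pm\ev^*\xi\), since \(i>0\). Now apply Lemma~\ref{lem:stokes}.
\end{proof}

\section{Compactification and vanishing}\label{sec:vanishing}

It remains to kill \(\beta\) by Frobenius. The schemes \(M_\kappa\) are not proper, so we
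first extend \(\beta\) to a compactification. This is possible away from \(o\), and it is
the step that requires \(m\) to be large. For an active cell, put
\(W_\kappa^\circ=\Lambda_\sigma\times(P_I\setminus o)\), and let \(M_\kappa^\circ\) be its
preimage in \(M_\kappa\). These form diagrams \(W^\circ\) and \(M^\circ\) on \(\cC^+\).

\subsection{Boundedness of the functionals}

Taking graphs identifies \(M^\circ_\kappa\) with an open subscheme of the relative Hilbert
scheme of \(C_\kappa\times X\) over \(W^\circ_\kappa\). Only finitely many Hilbert polynomials
occur, and we keep only these. The pairs \((\Gamma,\theta)\), with \(\Gamma\) in the Hilbert
scheme and \(\theta:R^1\pi_*\cO_\Gamma\to\cQ_\sigma\otimes\cL\), are represented by a scheme
that is affine of finite type over it, because \(R^1\pi_*\) commutes with base change. The
functional \(\theta_\kappa\) immerses \(M_\kappa^\circ\) in this scheme. Let \(H_\kappa\) be the
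reduced closure of the image.

\begin{proposition}\label{prop:bounded}
The scheme \(H_\kappa\) is proper over \(W_\kappa^\circ\).
\end{proposition}

\begin{proof}
It suffices to check the valuative criterion for a discrete valuation ring \(R\) over
\(W_\kappa^\circ\) whose fraction field \(K\) maps to a generic point of \(M_\kappa^\circ\). By
smoothness, \(\Spec K\) lies over the generic point of \(W^\circ_\kappa\). The graph extends
to a flat curve \(\Gamma\) over \(R\), and we must show that \(\theta_\kappa\) is integral on
\(H^1(\Gamma,\cO)\). We may extend \(R\) freely. In particular, we assume that it is
complete with algebraically closed residue field, and that the polynomials below split
over \(K\).

Normalize the coordinates so that all \(|c_j|\le1\) and \(\max_a|t_{d,a}|=1\). Since
\(\Spec R\) avoids \(o\), there is a direction \(d_0=(\rho_0,l_0)\in I\) with
\(|t_{d_0,a}|=1\) for some \(a\ge1\).

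\emph{Step 1: \(\theta_\kappa\) as a differential form.}
Let \(\widetilde C\) be the normalization of \(\Gamma_K=C_{\kappa,K}\). After extending \(K\)
it is a disjoint union of smooth curves, each separable over the \(z\)-line. Put
\(u_d=y_d/s_d\), so that \(u_d^m=\Phi_d\). The coordinates of \(dz/(z-c)\) in a basis of
\(\cQ_\sigma\) are forms \(h\,dz/g_{\sigma_-}\) with \(h\in R[z]\) of degree \(<|\sigma_-|\). The
corresponding coordinate of \eqref{eq:theta} is
\(\varphi\mapsto m^{-|J|}\operatorname{Tr}(\varphi\eta)\), where
\[
  \eta=\frac{h\,dz}{g_{\sigma_-}}\prod_{d\in J}u_d^{-1}.
\]

We claim that \(\eta\) is regular on \(\widetilde C\). For \(d\notin I\), the function \(u_d\) is
locally a root of unity. For \(d\in I\), the function \(u_d^{-1}\) vanishes above the poles
of \(h\,dz/g_{\sigma_-}\), which are simple. Because the parameters are generic, the zeros
of the \(\Phi_d\) with \(d\in I\) are simple, pairwise distinct, and different from the
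\(c_j\) and from \(\infty\). Above such a zero, \(dz/u_d\) vanishes to order \(m-2\). This proves
the claim. Up to a unit, the coordinate of \(\theta_\kappa\) is thus the Serre pairing with
\(\eta\) on \(H^1(\widetilde C,\cO)\).

After a further finite extension, \(\widetilde C\) has a semistable model \(\mathcal Y\) with
a morphism to \(\Gamma\) \cite{Liu06}. It suffices to show that
\(\eta\in H^0(\mathcal Y,\omega_{\mathcal Y/R})\). This can be checked at the generic points
of the special fibre.

\emph{Step 2: a lower bound for \(\Phi_d\).}
Fix such a point, and write \(|\cdot|\) for the resulting norms on functions and on forms.
As \(\mathcal Y\) is smooth over \(R\) there, every nonzero function \(\varphi\) is a constant
times a unit, so \(|d\varphi|\le|\varphi|\). In particular \(|z-a|\ge|dz|\) for all
\(a\in K\), and
\[
  \lambda:=\frac{|dz|}{\max(1,|z|)}\in(0,1].
\]
Let \(d=(\rho,l)\in J\) and \(g=g_\rho\). For \(a\in K\) with \(g-a\) split, we have
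\[
  |g-a|\ge\lambda^N\max(|g|,|a|).
\]
Indeed, this is clear if \(|g|\ne|a|\). Otherwise use \(|g-a|\ge|dz|^{|\rho|}\) and
\(|g|\le\max(1,|z|)^{|\rho|}\). Since \(p\nmid m\), at most one of the factors \(g-\zeta a\) of
\(g^m-a^m\) has norm less than \(\max(|g|,|a|)\). With \(v=g^m\), it follows that
\[
  |v-a^m|\ge\lambda^N\max(|v|,|a^m|).
\]
The exponent of \(\lambda\) does not depend on \(m\). Now \(v^N\Phi_d\) is a polynomial of
degree \(\le2N\) in \(v\). Factor it, and use that the Gauss norm of radius \(|v|\) is
multiplicative. This gives
\[
  |\Phi_d|\ge\lambda^{2N^2}\max_{0\le a\le N}|t_{d,a}|^m\max(|v|^a,|v|^{-a}).
\]
Consequently
\begin{equation}\label{eq:u-bound}
  |u_d|\ge\lambda^{2N^2/m}\quad(d\in J),\qquad
  |u_{d_0}|\ge\lambda^{2N^2/m}\,|g_{\rho_0}|^{-1}.
\end{equation}

\emph{Step 3: the bound for \(\eta\).}
If \(|z|>1\), then \(|h\,dz/g_{\sigma_-}|\le\lambda\). If \(|z|\le1\), then
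\(|h\,dz/g_{\sigma_-}|\le\lambda/|g_{\rho_0}|\), because \(g_{\sigma_-}\) divides \(g_{\rho_0}\)
in \(R[z]\). In both cases \eqref{eq:u-bound} and \eqref{eq:constants} give
\(|\eta|\le\lambda^{1-2N^2|J|/m}\le1\).
\end{proof}

\begin{corollary}\label{cor:compactification}
There are a diagram \(\overline M\) on \(\cC^+\), proper over \(W^\circ\), and a morphism
\(M^\circ\to\overline M\) over \(W^\circ\), such that the restriction of \(\beta\) to
\(H^{i-1}(M^\circ,\cQ\otimes\cL)\) comes from a class
\(\overline\beta\in H^{i-1}(\overline M,\cQ\otimes\cL)\).
\end{corollary}

\begin{proof}
Form the fibre product over \(W_\kappa^\circ\) of the schemes
\(H_{\kappa'}\times_{W^\circ_{\kappa'}}W^\circ_\kappa\), indexed by all arrows
\(\kappa\to\kappa'\), including the identity. Let \(\overline M_\kappa\) be the reduced closure
of \(M_\kappa^\circ\) in it. This is proper over \(W_\kappa^\circ\), and the projections make
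\(\overline M\) a diagram.

Each \(\overline M_\kappa\) carries a pair \((\Gamma,\theta)\) for every arrow out of \(\kappa\).
On the dense open subscheme \(M_\kappa^\circ\), the pairs for \(a_\rho\), \(b_\rho\) and \(a_d\)
agree with the pair for the identity, after restriction to \(\cQ_\sigma\). There, too, the
immersion \(\iota_{d,\zeta}\times\mathrm{id}_X\) carries the curve for \(b_{d,\zeta}\) into the
curve for the identity, and \eqref{eq:slices} holds. All of these are closed conditions,
so they hold on \(\overline M_\kappa\). As in Proposition~\ref{prop:transgression}, the cycles
\([\Gamma,\emptyset,\mathrm{pr}_X,\theta]\) now define a chain map from the pointed diagram
of \(\overline M\) to \(\cZ_1\). Its composite with \(\xi_1\) is \(\overline\beta\).
\end{proof}

\subsection{Frobenius pullback}

From now on \(q=p^e\) is a power of \(|\bF|\), so that \(F^e\) is \(\bF\)-linear. The morphism
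\(F^e\) maps \(M_\kappa[q]\) into the locus of \(M_\kappa\) where all the \(c_j\) coincide. Taking
\(c\) to be their common value lifts it to a morphism of diagrams
\[
  \phi_q:M[q]\longrightarrow\widehat M .
\]
It satisfies \(\phi_q^*\cL=\cL^q\) and \(\phi_q^*\ev^*\xi=\psi^*\xi\).

\begin{theorem}[Vanishing on jets]\label{thm:jet-vanishing}
For all sufficiently large powers \(q\) of \(|\bF|\), and \(q'\gg q\), the class \(\psi^*\xi\)
vanishes in \(H^i(\alpha_q,R\Gamma(\Jet_{q'}X,\cO))\).
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:transgression}, the class \(\pm\psi^*\xi\in H^i(M^0[q],\cO)\) is the
coboundary of \(\phi_q^*\beta\in H^{i-1}(M^+[q],\cL^q)\). By Proposition~\ref{prop:special}, it
suffices to show that \(\phi_q^*\beta=0\).

\emph{Step 1: removing the point \(o\).}
For an active cell, \(M_\kappa[q]\) is smooth over \(\Lambda_\sigma[q]\times P_I\). It is
therefore Cohen--Macaulay, and the preimage of \(o\) has codimension at least \(N=i+1\). So
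local cohomology along this preimage vanishes in degrees \(\le i\). It is thus enough to
prove that \(\phi_q^*\beta\) vanishes on \(M^\circ[q]\).

\emph{Step 2: a factorization independent of \(q\).}
Let \(E\) and \(K\) be the derived direct images on \(W^\circ\) of the structure sheaves of
\(\overline M\) and \(M^\circ\). Each \(E_\kappa\) is perfect by properness. Each \(K_\kappa\) is
represented by a \v Cech complex of flat sheaves, because \(M_\kappa^\circ\) is flat over
\(W_\kappa^\circ\). Choose a factorization \(E\to E'\to K\) as in
Lemma~\ref{lem:factorization}.

The Frobenius pullback of the class \(\overline\beta\) of
Corollary~\ref{cor:compactification} lies in
\[
  H^{i-1}(\overline M,F^{e*}\cQ\otimes\cL^q)
  =H^{i-1}(W^\circ,E\otimes F^{e*}\cQ\otimes\cL^q).
\]
Here \(F^{e*}\cQ_\sigma=\cO[z]/\prod_{j\in\sigma_-}(z-c_j^q)\), and \(z\mapsto c_j^q\) defines a
map of modules \(F^{e*}\cQ\to\cO_{W^\circ[q]}\) on the diagram. By the definition of
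\(\phi_q\), the restriction of \(\phi_q^*\beta\) to \(M^\circ[q]\) is the image of
\(F^{e*}\overline\beta\) under the maps induced by
\[
  E\otimes F^{e*}\cQ\longrightarrow E'\otimes^{\mathbf L}\cO_{W^\circ[q]}
  \longrightarrow K\otimes^{\mathbf L}\cO_{W^\circ[q]} .
\]

\emph{Step 3: Serre vanishing.}
Each \(E'_\kappa\) is a bounded complex of vector bundles in degrees \(\ge0\). Restrict these
finitely many bundles to the fibre \(P_I\setminus o\) over the origin of \(\Lambda_\sigma\).
Since \(\dim P_I\ge i+1\), Lemma~\ref{lem:serre} shows that their twists by \(\cL^q\) have no
cohomology in degrees \(<i\) once \(q\) is large. The module \(\cO_{\Lambda_\sigma[q]}\) is an
iterated extension of copies of the residue field at the origin. Hence
\[
  H^j\bigl(W_\kappa^\circ,E'_\kappa\otimes^{\mathbf L}\cO_{W_\kappa^\circ[q]}\otimes\cL^q\bigr)=0
  \qquad(j<i)
\]
for every active cell. The same then holds for the cohomology of the diagram. So the
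image of \(F^{e*}\overline\beta\) vanishes already at the middle term in Step~2.
\end{proof}

\begin{theorem}[Vanishing]\label{thm:main}
If \(X\) is smooth, projective and separably rationally connected, then
\(H^i(X,\cO_X)=0\) for all \(i>0\).
\end{theorem}

\begin{proof}
Given \(\xi\), Theorem~\ref{thm:jet-vanishing} provides \(q'\ge q>i\) with \(\psi^*\xi=0\).
Theorem~\ref{thm:detection} then gives \(\xi=0\).
\end{proof}

\section{Applications}\label{sec:applications}

We finish with the consequences stated in Theorem~D. The first concerns the slope
spectral sequence \(H^j(X,W\Omega^a_X)\Rightarrow H^{a+j}_{\mathrm{crys}}(X/W)\) of
\cite{Ill79}, its domino numbers \(T^{a,j}\) \cite{IR83}, and the deformation functors
\(\Phi^j_X\) of \(H^j(X,\mathbb G_m)\) \cite{AM77}.

\begin{corollary}[Witt vector cohomology]\label{cor:witt}
For \(j>0\) and \(n\ge1\), the groups \(H^j(X,W_n\cO_X)\), \(H^j(X,W\cO_X)\) and
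\(H^j_{\mathrm{\acute et}}(X,\mathbb Z/p^n)\) vanish, and so do \(\Phi_X^j\) and \(T^{0,j}\).
Frobenius on \(H^j_{\mathrm{crys}}(X/W)\) is \(p\) times a semilinear endomorphism.
\end{corollary}

\begin{proof}
The sheaf \(W_n\cO_X\) is an iterated extension of copies of \(\cO_X\). The same is true of
\(1+\mathfrak m\otimes\cO_X\) for a local Artin \(k\)-algebra with maximal ideal
\(\mathfrak m\). This gives the statements on \(W_n\cO_X\) and \(\Phi^j_X\). Passing to the limit
treats \(W\cO_X\), and hence \(T^{0,j}\). The Artin--Schreier--Witt sequence treats
\(\mathbb Z/p^n\), since \(F-1\) is surjective on \(W_n(k)\). Finally,
\(H^j(X,W\Omega_X^{\ge1})\to H^j_{\mathrm{crys}}(X/W)\) is now bijective. On
\(W\Omega_X^{\ge1}\), Frobenius is \(p\) times the chain map given by \(p^{a-1}F\) in degree
\(a\).
\end{proof}

\begin{corollary}[Families]\label{cor:families}
Let \(\pi:\mathcal X\to S\) be a smooth projective morphism of noetherian schemes whose
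geometric fibres are separably rationally connected. Then \(R\pi_*\cO_{\mathcal X}=\cO_S\).
If \(S\) is the spectrum of a complete local ring with closed point \(s\), then
\(\operatorname{Pic}(\mathcal X)\to\operatorname{Pic}(\mathcal X_s)\) is bijective.
\end{corollary}

\begin{proof}
The structure sheaves of the fibres have no higher cohomology, by Theorem~\ref{thm:main}
in characteristic \(p\) and by Hodge symmetry in characteristic zero. The first assertion
follows by cohomology and base change. The vanishing of \(H^1\) and \(H^2\) on
\(\mathcal X_s\) shows that a line bundle extends uniquely to each infinitesimal
neighbourhood. Grothendieck's existence theorem gives the second assertion.
\end{proof}

\begin{corollary}[Index]\label{cor:index}
Let \(Y\) be a smooth projective variety of dimension \(r\) over any field, and assume that
\(Y\) is geometrically separably rationally connected. Then \(\chi(\cO_Y)=1\), and \(Y\) has a
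zero-cycle of degree \(\prod_\ell\ell^{\lfloor r/(\ell-1)\rfloor}\).
\end{corollary}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:families}. The displayed integer is the
denominator of the \(r\)-th Todd polynomial \cite[Lemma~1.7.3]{Hir66}. The numerator is an
integral polynomial in the Chern classes of \(T_Y\). It defines a zero-cycle, which has the
stated degree by the Riemann--Roch theorem.
\end{proof}

\end{document}
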